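# Time quasi-periodic gravity water waves of large amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that Cantor families of time quasi-periodic solutions of the pure gravity water waves equations in finite depth, with any number of frequencies, bifurcate from Stokes waves of arbitrary amplitude. This holds at almost every point of the two-parameter family containing the global branches of Stokes waves. The solutions are linearly stable exactly when the underlying Stokes wave is spectrally stable. The main difficulty is that neither the Stokes wave nor its spectrum is explicit, and that its eigenvalues collide and may leave the imaginary axis. We obtain the non-degeneracy conditions by continuing linear relations among the eigenvalues along the family, back to zero amplitude. The solutions are then constructed by a Nash–Moser scheme that needs neither action-angle variables nor tame estimates for the inverse.

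*Keywords:* Water waves, Stokes waves, KAM for PDEs, quasi-periodic solutions, global bifurcation.

## 1. Introduction

We consider a two-dimensional, incompressible, irrotational ideal fluid over a flat bottom at depth $h$, moving under gravity alone. The gravity constant is $1$ and the motion is $2\pi$-periodic in $x$. Let $\eta$ be the surface elevation and $\psi$ the trace of the velocity potential. By [25, 14], $U=(\eta,\psi)$ solves

$$
\partial_tU=X(U,h):=\Big(G\psi,\ -\eta-\frac{\psi_x^2}{2}+\frac{(G\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}\Big),\tag{1.1}
$$

where $G=G(\eta,h)$ is the Dirichlet–Neumann operator. As usual $\eta$ has zero average and $\psi$ is taken modulo constants. The fluid velocity at the surface is $(V,B)$, where

$$
B=\frac{G\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .
$$

Two kinds of recurrent water waves are known. Steady waves are understood at every amplitude: the branches of Stokes waves continue from the flat surface to the wave of extreme form [19, 3, 2], and they are locally analytic curves [11, 12].

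Unsteady waves lead to small divisor problems. Time periodic standing waves were constructed by Plotnikov–Toland [22], Iooss–Plotnikov–Toland [18] and, with surface tension, Alazard–Baldi [1]. Quasi-periodic standing waves are due to Berti–Montalto [10] with surface tension and to Baldi–Berti–Haus–Montalto [4] for pure gravity. Quasi-periodic traveling waves were obtained by Berti–Franzoi–Maspero [7], Feola–Giuliani [16] and, in three dimensions, Feola–Montalto–Terracina [17]. See the survey [6]. All these solutions are small perturbations of a flat surface.

Far from equilibrium, KAM theorems for fluid and dispersive equations have relied on integrability [20, 9] or on an explicit unperturbed solution [8]. A large Stokes wave offers neither. In this paper we construct quasi-periodic solutions of (1.1) with no smallness assumption on the wave.

### 1.1 Main result

A *Stokes wave* is a smooth solution $S(x-ct)$ of (1.1) with $\eta$ even, $\psi$ odd and $V<c$. A *chart* is a family $\lambda\mapsto(S,c,h)(\lambda)$ of Stokes waves, defined on a connected open subset of $\mathbb R^2$, real analytic in $(\lambda,x)$ and not identically flat.

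The basic examples are the *small amplitude charts*. They are parametrized by amplitude and depth, and they contain the flat states with $c^2=\tanh h$ for $h$ in an interval. Two charts are *linked* if they parametrize the same set of waves on non-empty open subsets of their domains. A chart is *principal* if a finite chain of links joins it to a small amplitude chart. Proposition B.1 shows that **every wave on the global branches of Stokes waves in finite depth lies in a principal chart.**

In the moving frame, the linearization at a Stokes wave is

$$
\mathcal A(\lambda)=c\,\partial_x+d_UX(S,h).
$$

It anticommutes with the involution $\rho(\eta,\psi)(x)=(\eta,-\psi)(-x)$. An *elliptic mode* on a ball $\Lambda$ of the chart is an analytic function $\mu>0$ such that $i\mu(\lambda)$ is a simple eigenvalue of $\mathcal A(\lambda)$ for all $\lambda\in\Lambda$. We fix an analytic eigenfunction $v(\lambda)\ne0$, of any size, with $\rho v=\bar v$.

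**Theorem 1.1 (KAM near Stokes waves of any amplitude).** *Consider any principal chart.*

*(i) For almost every $\lambda$, the operator $\mathcal A(\lambda)$ has infinitely many simple eigenvalues $i\mu$ with $\mu>0$. Each of them continues to an elliptic mode on a ball around $\lambda$.*

*(ii) Let $\nu\geq1$. Among any $2\nu$ distinct elliptic modes on a ball $\Lambda$ there are $\nu$ modes $\vec\mu=(\mu_1,\dots,\mu_\nu)$ with the following property. For every large $s$ there are compact sets $\mathcal G_\varepsilon\subset\Lambda$ with*

$$
\lim_{\varepsilon\to0}|\Lambda\setminus\mathcal G_\varepsilon|=0
$$

*such that, for $\lambda\in\mathcal G_\varepsilon$, system (1.1) at depth $h(\lambda)$ has a solution $U(\widetilde\omega t,x-\widetilde ct)$, with $\widetilde\omega\in\mathbb R^\nu$ Diophantine and*

$$
U(\varphi,x)=S(\lambda,x)+\varepsilon\sum_{i=1}^{\nu}\operatorname{Re}\big(e^{i\varphi_i}v_i(\lambda,x)\big)+\varepsilon\, r(\varphi,x).
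$$

*Moreover $\|r\|_{H^s(\mathbb T^{\nu+1})}+|\widetilde\omega-\vec\mu(\lambda)|+|\widetilde c-c(\lambda)|\to0$ as $\varepsilon\to0$, uniformly on $\mathcal G_\varepsilon$.*

**Theorem 1.2 (Linear stability).** *The sets $\mathcal G_\varepsilon$ can be chosen so that the following holds. If the spectrum of $\mathcal A(\lambda)$ is purely imaginary, the solutions of the equation linearized at $U$ grow at most linearly in time in the norm $\|\hat\eta\|_{L^2}+\|\hat\psi-B\hat\eta\|_{H^{1/2}}$. Otherwise one of them grows exponentially.*

The linear growth is the usual shear along an invariant torus. We add three comments.

1. By the Borel–Cantelli lemma, almost every wave of a principal chart is a limit of quasi-periodic waves of the same depth, for every $\nu$ and in every Sobolev norm. If the depth may vary slightly, *every* wave on the global branches is such a limit, however close it is to the extreme wave.

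2. The Stokes wave is not assumed to be stable, and there is no spectral hypothesis left to verify.

3. As in [4], the depth serves as a parameter. We make no claim at a prescribed depth or in infinite depth. The choice of $\nu$ modes among $2\nu$ avoids a degeneracy at zero amplitude, and we do not know whether it is necessary.

### 1.2 Ideas of the proof

**Reduction up to smoothing operators.** We follow the strategy of [4]: good unknown, straightening of the transport term, and conjugation by the flows of $if|D|^{1/2}$ introduced in [1, 10]. Here the changes of variables are far from the identity, and the smoothing remainder is not small.

**Non-degeneracy.** Degenerate KAM theory [23, 5] requires that the eigenvalues satisfy no identical linear relations. Individual eigenvalues cannot be followed along the family. We show instead that the *existence* of eigenvalues satisfying given relations propagates through a whole chart (Lemma 4.1). It therefore reaches the flat states, where it can be disproved.

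**Diagonalization.** The large eigenvalues are separated by spectral projectors, and a KAM scheme removes the dependence on $\varphi$. The $2\nu+2$ resonant directions are kept as one matrix block, and the small divisors are determinants.

**Nash–Moser scheme.** The frequencies are unknowns, as in [15]. We prove reducibility at a single finite regularity. This suffices because the resulting inverse enlarges Fourier supports by at most a constant factor, up to a small error.

**Notation.** We write $d=\nu+1$, $\theta=(\varphi,x)\in\mathbb T^d$, $p=(\ell,j)\in\mathbb Z^d$, $\langle p\rangle=1+|p|$ and $D=-i\partial_x$. The average of a function $f$ is $\langle f\rangle$. The norm of $H^r(\mathbb T^d)$ is $\|\cdot\|_r$, and $P_N$ is the projector on $|p|\le N$. All operators act on functions with zero $x$-average, and $\Pi$ is the projector onto them. We fix a smooth even function $\chi$, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $(-1,1)$. On functions of $\theta$, the involution is $\rho(\eta,\psi)(\theta)=(\eta,-\psi)(-\theta)$.

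## 2. Functional setting

### 2.1 Regular quantities

We shall linearize at points

$$
(\omega,c,U)=(\vec\mu,c,S)(\lambda)+\delta\mathsf u ,\tag{2.1}
$$

where $\lambda$ lies in a closed ball $\Lambda'\subset\Lambda$ and $\mathsf u$ lies in the unit ball of $\mathbb R^{\nu+1}\times H^s$. Let $\tau$ and a small $\gamma>0$ be Diophantine constants.

A quantity with values in a Banach space is *regular* if it has the form

$$
f=f^0(\lambda)+\delta f^1(\lambda,\mathsf u),
$$

where $f^0$ is independent of $\varphi$ and $\gamma$, and $f^0,f^1$ have bounded derivatives up to order $k$ in $(\lambda,\mathsf u)$, uniformly for small $\delta$. The bounds on $f^1$ may depend on $\gamma$.

Each construction below loses finitely many derivatives. A *regular function* is one that is regular in $C^r$, with $k$ and $r$ as large as we wish, provided $s$ is large and $\delta$ is small. The phrases "for every $M$" and "for every $n$" are understood in the same way. No uniformity in these indices is needed.

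Regularity is preserved by products, by composition with smooth maps, and by composition and inversion of diffeomorphisms. Let $\mathcal D=\omega\cdot\partial_\varphi-m_1\partial_x$ with $m_1>0$ regular. Then regularity is also preserved by

$$
\mathcal D^{-1}f:=\sum_{p\ne0}\frac{\chi\big(\gamma^{-1}\langle p\rangle^\tau(\omega\cdot\ell-m_1j)\big)}{i(\omega\cdot\ell-m_1j)}\,\hat f(p)e^{ip\cdot\theta}.
$$

Indeed $f^0$ has only modes with $\ell=0$, for which the cut-off equals $1$. We have $\mathcal D\mathcal D^{-1}f=f-\langle f\rangle$ whenever

$$
|\omega\cdot\ell-m_1j|\ge2\gamma\langle p\rangle^{-\tau}\qquad\forall p\ne0.\tag{2.2}
$$

### 2.2 Pseudo-differential operators

The Fourier basis of $\mathbb C^2$-valued functions of $x$ is labelled by $a=(j,\sigma)$, with $j\neq0$ and $\sigma=\pm$. We put $\langle a\rangle=|j|$. Let $\mathcal R_M$ be the space of operators $R(\varphi)$ with

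$$
|R|_M=\sum_{\ell,a,a'}(|\ell|+\langle a\rangle+\langle a'\rangle)^M|R_{aa'}(\ell)|<\infty .
$$

Then $|RR'|_M\lesssim|R|_M|R'|_0+|R|_0|R'|_M$. An operator is *smoothing* if it is regular in every $\mathcal R_M$.

For $\alpha\in\frac12\mathbb Z$, let $OP^\alpha$ consist of the operators which, for every $M$, are the sum of a regular element of $\mathcal R_M$ and of finitely many terms

$$
\Pi f(\theta)\,e(D)|D|^{\alpha'},\qquad \alpha'\in\tfrac12\mathbb Z,\quad\alpha'\le\alpha,\quad e\in\{1,\operatorname{sign}\},\tag{2.3}
$$

where $f$ is a regular matrix-valued function. By Taylor's formula for $|j|^\alpha$, orders add under composition, and the commutator of two diagonal operators gains one order. Commutation with $\mathcal D$ differentiates the coefficients.

**Lemma 2.1 (Flows).** *Let $Y\in OP^0$, or let $Y=i\Pi f|D|^{1/2}$ with $f$ regular, real and diagonal. For $|t|\le1$, the operator $e^{tY}$ is bounded on each $H^r(\mathbb T)$. Any $n$ derivatives in $\varphi,\lambda,\mathsf u$, or commutators with $\partial_x$, turn it into an operator $H^r\to H^{r-n/2}$. Multiplication by $e^{tY}$ on either side preserves smoothing operators.*

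*Let $T\in\mathcal D+OP^{1/2}$. If $Y$ has negative order, or if $Y$ and $T$ are diagonal, then*

$$
e^{-Y}Te^Y=T+[T,Y]+\tfrac12[[T,Y],Y]+\dots
$$

*up to a regular remainder in $\mathcal R_M$, for every $M$.*

*Proof.* The operators $Y+Y^*$ and $[|D|^r,Y]|D|^{-r}$ are bounded on $L^2$, so the energy estimate gives the flow. By Duhamel's formula each derivative inserts one factor of order $1/2$. Hence the matrix entries of $e^{tY}$ and of its parameter derivatives are $O(|j'|^{(n+k+1)/2}\langle\ell,j-j'\rangle^{-n})$ for every $n$. This gives the statement on smoothing operators.

The expansion is Taylor's formula in $t$. Its remainder is an integral of $e^{-tY}T_ne^{tY}$, where the $n$-th commutator $T_n$ has order at most $1-n/2$. ∎

### 2.3 Local operators

An operator on $\mathbb T^d$ has *type $(\alpha,n)$*, with $\alpha\ge0$, if its matrix satisfies

$$
|T_{pp'}|\le C\langle p'\rangle^\alpha\quad\text{for all }p,p',\qquad |T_{pp'}|\le C\langle p\rangle^{-n}\quad\text{if }\langle p\rangle\ge C\langle p'\rangle .
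$$

**Lemma 2.2.** *Let $n$ be large compared with $\alpha,\alpha',r$. A product of operators of types $(\alpha,n)$ and $(\alpha',n)$ has type $(\alpha+\alpha'+d,\,n-\alpha-\alpha'-d)$. An operator $T$ of type $(\alpha,n)$ maps $H^{r+\alpha+d+1}$ to $H^r$, and for some $C$*

$$
\|(I-P_{CN})TP_Nf\|_r\lesssim N^{r+d-n}\|f\|_0 .
$$

*Proof.* Split $\sum_{p'}T_{pp'}T'_{p'p''}$ at $\langle p'\rangle=C\langle p''\rangle$ for the first bound, and at $\langle p'\rangle=\langle p\rangle/C$ for the second. The other two statements are Hilbert–Schmidt estimates. ∎

### 2.4 Two standard estimates

**Lemma 2.3 (Quadratic scheme).** *Let $K_n=K_0^{(3/2)^n}$, $M\ge3\alpha+4$ and $x_0\le y_0$. Suppose that, as long as $K_n^\alpha x_n$ is small,*

$$
x_{n+1}\le C(K_n^{-M}y_n+K_n^\alpha x_n^2),\qquad y_{n+1}\le Cy_n .
$$

*If $K_0$ is large and then $y_0$ is small, we have $\sum_nK_n^\alpha\big(x_n+\sqrt{x_ny_n}\big)\lesssim y_0$.*

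*Proof.* By induction, $y_n\le C^ny_0$ and $x_n\le y_0K_{n-1}^{1-M}$ for $n\ge1$. ∎

We also use Rüssmann's lemma [23, Theorem 17.1], applied locally to real or imaginary parts. If $f$ is bounded in $C^{m+1}$ on a closed ball and $\max_{|\beta|\le m}|\partial^\beta f|\ge c_0>0$ there, then

$$
|\{|f|\le t\}|\le Ct^{1/m},\tag{2.4}
$$

where $C$ depends only on these bounds and on the ball.

## 3. Reduction of the linearized operator up to smoothing operators

### 3.1 Linearized good unknown

Let $\mathcal L=\omega\cdot\partial_\varphi-c\partial_x-d_UX(U,h)$ at the point (2.1), and let $\mathcal Z(\zeta,\varpi)=(\zeta,\varpi+\Pi B\zeta)$. The shape derivative formula [21] gives the algebraic identity [4, Section 6]

$$
\mathcal Z^{-1}\mathcal L\mathcal Z=\begin{pmatrix}\omega\cdot\partial_\varphi-\partial_x\circ b&-G\\ \Pi\mathfrak g&\omega\cdot\partial_\varphi-\Pi b\,\partial_x\end{pmatrix},\tag{3.1}
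$$

where

$$
b=c-V,\qquad \mathfrak g=1+(\omega\cdot\partial_\varphi-b\partial_x)B .
$$

The functions $b$ and $\mathfrak g$ are regular, and $b^0>0$ by definition. Also $\mathfrak g^0=-\partial_yP$ on the surface, where $P$ is the pressure. Since $P$ is superharmonic, vanishes on the surface and has $\partial_yP=-1$ on the bottom, Hopf's lemma gives $\mathfrak g^0>0$.

### 3.2 Straightening the first order vector field

**Lemma 3.1.** *There are a regular function $\beta(\theta)$ with $1+\beta_x>0$ and a regular constant $m_1>0$ such that (2.2) implies*

$$
(\omega\cdot\partial_\varphi-b\partial_x)(x+\beta)=-m_1 .
$$

*Moreover $m_1^0=\langle1/b^0\rangle^{-1}$ and $1+\beta_x^0=m_1^0/b^0$.*

*Proof.* In the variable $x+\beta^0$ the coefficient $b$ becomes $m^{(0)}+f_0$, with $m^{(0)}=m_1^0$ and $f_0=O(\delta)$. Put $\mathcal D_n=\omega\cdot\partial_\varphi-m^{(n)}\partial_x$, and define for all values of the parameters

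$$
g_n=\mathcal D_n^{-1}P_{K_n}f_n,\qquad m^{(n+1)}=m^{(n)}+\langle f_n\rangle,
$$

$$
f_{n+1}(\varphi,x+g_n)=(I-P_{K_n})f_n+f_n\partial_xg_n .
$$

When the cut-offs equal $1$, the change of variable $x+g_n$ turns the coefficient $m^{(n)}+f_n$ into $m^{(n+1)}+f_{n+1}$.

Measure the $i$-th parameter derivatives, $i\le k$, in $H^{r-i}$. Let $x_n$ and $y_n$ be the resulting norms of $f_n$ for $r=k+d+2$ and $r=k+d+2+M$. The usual product and composition estimates give the inequalities of Lemma 2.3, with $\alpha\ge\tau+1$ depending only on $k,\tau,d$. By interpolation the $g_n$ are summable in the intermediate norm, with sum $O(\delta)$. Hence the composed diffeomorphisms converge, and $m^{(n)}\to m_1$. Since $M$ is arbitrary, the limits are regular.

Finally $|m^{(n)}-m_1|\lesssim\delta K_n^{-\alpha}$. For small $\delta$, condition (2.2) therefore makes all the cut-offs equal to $1$. ∎

Define

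$$
\mathcal B(z,w)=\big((1+\beta_x)\,z(\varphi,x+\beta),\ \Pi\, w(\varphi,x+\beta)\big).
$$

By Lemma A.1 and (2.2), this map conjugates (3.1) to

$$
\mathcal D+\begin{pmatrix}0&-|D|+R\\ \Pi A&0\end{pmatrix},\qquad A(\varphi,x+\beta)=\mathfrak g\,(1+\beta_x)>0,\tag{3.2}
$$

with $R$ smoothing. The operator (3.2) is defined whether or not (2.2) holds. We put $m_{1/2}=\langle\sqrt A\rangle$. Then

$$
m_{1/2}^0=\big\langle(\mathfrak g^0)^{1/2}(m_1^0/b^0)^{3/2}\big\rangle ,
$$

so $m_1^0$ and $m_{1/2}^0$ depend only on the Stokes wave and are analytic in $\lambda$.

### 3.3 Symmetrization and reduction of the lower orders

**Proposition 3.2.** *For every $M$ there are an invertible operator $\mathcal T_1(\varphi)$, a regular $R\in\mathcal R_M$, and finite sums with regular coefficients*

$$
\Omega_{j,\sigma}=m_1j+\sigma m_{1/2}|j|^{1/2}+\sum_{n\ge0}m_{n,\sigma,\operatorname{sign}j}\,|j|^{-n/2},\tag{3.3}
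$$

*such that (2.2) implies*

$$
\mathcal T_1^{-1}\mathcal L\mathcal T_1=\omega\cdot\partial_\varphi-i\operatorname{diag}\Omega_a-R .
$$

*At $\delta=0$ the identity holds unconditionally. The operators $\mathcal T_1^{\pm1}$ have type $(2d+1,n)$ for every $n$.*

*Proof.* *Step 1: symmetrization.* In (3.2) substitute $z=\Pi A^{-1/2}|D|^{1/2}\tilde z$. This substitution is invertible: if $f>0$, the inverse of $\Pi f$ differs from $\Pi f^{-1}$ by a smoothing operator of rank one. In the variables $\tilde z-i\sigma w$, $\sigma=\pm$, the operator becomes

$$
\mathcal D-i\Sigma\,\Pi\sqrt A\,|D|^{1/2}+OP^0,\qquad\Sigma=\operatorname{diag}(1,-1).
$$

*Step 2: decoupling.* Let $T$ be the leading off-diagonal term, of order $\alpha\le0$. Conjugate by $e^Y$, where $Y$ is the leading term of $(2i)^{-1}\Sigma A^{-1/2}T|D|^{-1/2}$. The commutator of $Y$ with the term of order $1/2$ cancels $T$. All other new terms have order at most $\alpha-\frac12$. After finitely many steps the off-diagonal part has arbitrarily negative order, and we put it in the remainder.

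*Step 3: the diagonal terms.* Consider a diagonal term (2.3) of order $\alpha\le\frac12$, starting from the highest order. Conjugate by $e^Y$ with

$$
Y=-\Pi(\mathcal D^{-1}f)\,e(D)|D|^\alpha .
$$

For $\alpha=\frac12$ we have $f=-i\Sigma\sqrt A$, so Lemma 2.1 applies. The commutator $[\mathcal D,Y]$ replaces $f$ by $\langle f\rangle$, and all other new terms have order at most $\alpha-\frac12$.

If (2.2) fails, we define the new operator by omitting the error $f-\langle f\rangle-\mathcal D\mathcal D^{-1}f$. In this way everything is defined and regular for all parameters. Finitely many steps give (3.3).

*Locality.* We have $\mathcal T_1=\mathcal Z\mathcal B\mathcal W$, where $\mathcal W$ collects Steps 1–3. By Lemma 2.1, the entries of $\mathcal W^{\pm1}$ are $O(|j'|^{(n+1)/2}\langle\ell,j-j'\rangle^{-n})$ for every $n$. So these operators have type $(1,n)$ for every $n$. The operators $\mathcal Z^{\pm1}$ and $\mathcal B^{\pm1}$ have type $(0,n)$, the latter by non-stationary phase. Lemma 2.2 concludes the proof. ∎

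## 4. Degenerate KAM theory

In this section $\delta=0$, and we omit the superscript $0$.

### 4.1 The spectrum of a Stokes wave

The operator $\mathcal Z^{-1}\mathcal A\mathcal Z:H^1\times H^{3/2}\to L^2\times H^{1/2}$ is analytic in $\lambda$, and it is elliptic because $b>0$. By Proposition 3.2 it is similar to

$$
\mathcal A_1=i\operatorname{diag}\Omega_a+R .
$$

Hence it has compact resolvent, its generalized eigenfunctions are smooth, and its eigenvalues have locally bounded real parts. Since $\mathcal A$ is real and anticommutes with $\rho$, the spectrum is symmetric about both axes.

Since $\mathcal A$ is Hamiltonian, its generalized kernel $E_0$ is a symplectic space. The involution $\rho$ reverses the symplectic form. Its eigenspaces $E_0^\pm\subset E_0$ are therefore isotropic and have equal dimension. As $\partial_xS\in E_0^-$, the eigenvalue $0$ has even multiplicity at least $2$. By continuity this also holds at the flat points of a chart.

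Delete two zeros from the spectrum. The remaining eigenvalues, counted with multiplicity, form pairs $\pm i\mu$. We call the numbers $\mu\in\mathbb C$, each defined up to sign, the *list of frequencies*.

At a flat state of a small amplitude chart, put $\omega_j=\sqrt{j\tanh(hj)}$. Then $m_1=c=\omega_1$ and $m_{1/2}=1$, and the list is

$$
j\omega_1+\sigma\omega_j,\qquad j\ge1,\quad\sigma=\pm,\quad(j,\sigma)\ne(1,-).\tag{4.1}
$$

### 4.2 Non-degeneracy

Consider a finite system

$$
\sum_{q}c_{iq}x_q=f_i(\lambda),\tag{4.2}
$$

with constant coefficients and analytic right-hand sides. We call it *solvable at $\lambda$* if it has a solution whose components are, up to signs, distinct entries of the list.

**Lemma 4.1 (Propagation).** *If (4.2) is solvable on a subset of positive measure of a chart, it is solvable on the whole chart. The same holds on a ball, when finitely many elliptic modes have been struck from the list.*

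*Proof.* For some $L$, the set where (4.2) has a solution with all $|\operatorname{Re}x_q|\le L$ has positive measure. Join a density point of this set to any other point by a path. The constants below are uniform on a compact neighborhood of the path, and we may take $L$ large.

For each $\sigma$, consecutive numbers $\Omega_{j,\sigma}$ differ by $m_1+o(1)$ as $|j|\to\infty$. Also $|\partial_\lambda\Omega_{j,\sigma}|\lesssim|j|$. So for each point $\lambda_*$ of the path there is $L'\in[L,L+1]$ such that the line $\operatorname{Re}\mu=L'$ stays at distance at least $c'$ from all the $\Omega_a(\lambda)$, for $|\lambda-\lambda_*|<c'/L$.

On this line $R\,(\operatorname{diag}\Omega_a-\mu)^{-1}$ is small. Indeed the denominators are $\gtrsim L$ when $\langle a\rangle\ll L$, and the other columns of $R$ are $O(L^{-M})$. Hence no frequency lies on the lines $\operatorname{Re}\mu=\pm L'$.

The Riesz projector for the strip between these lines is thus analytic on the ball $|\lambda-\lambda_*|<c'/L$. Divide its characteristic polynomial by the factors corresponding to the deleted eigenvalues. We see that the symmetric polynomials in the squares of the frequencies in the strip are analytic on this ball.

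Introduce auxiliary variables $t_i$ and form

$$
\prod_x\ \sum_it_i\Big(\sum_qc_{iq}x_q-f_i(\lambda)\Big),
$$

where $x$ runs over all signed choices of distinct entries in the strip. This is a polynomial in $t$ whose coefficients are analytic in $\lambda$. It is the zero polynomial exactly when (4.2) has a solution in the strip. So if there are solutions with bound $L$ on a subset of positive measure of the ball, there are solutions with bound $L+1$ on the whole ball.

Now move $\lambda_*$ a distance $c'/(2L)$ along the path and repeat with $L+1$. Since $\sum_n(L+n)^{-1}=\infty$, we reach the end of the path. ∎

Suppose the $f_i$ are constant combinations of $m_1$ and $m_{1/2}$. Then solvability is a property of the wave, and it passes through links. Consequently, **if such a system is solvable on a set of positive measure of a principal chart, it is solvable at the flat states for all $h$ in an interval.**

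**Lemma 4.2 (Non-degeneracy).** *On a principal chart, $m_1$ and $m_{1/2}$ are linearly independent. Among any $2\nu$ distinct elliptic modes on $\Lambda$ there are $\nu$ modes $\vec\mu$ such that:*

*(N1) the components of $\mathsf f=(\vec\mu,m_1,m_{1/2})$ are linearly independent functions;*

*(N2) for almost every $\lambda\in\Lambda$,*

$$
\vec\mu\cdot\ell+e\,x+e'x'\ne0
$$

*for all $\ell\in\mathbb Z^\nu$, all $(e,e')\in\{(1,0),(2,0),(1,1)\}$, and all $x,x'$ which are, up to signs, two distinct entries of the list other than $\mu_1,\dots,\mu_\nu$.*

*Proof.* We use that $1,\omega_1,\omega_2,\dots$ are linearly independent analytic functions of $h$ [4, Lemma 3.2]. The first assertion follows at once.

Suppose that every $\nu$-element subset $T$ of the given modes fails. If (N1) fails, a non-trivial linear relation holds on $\Lambda$. If (N2) fails, one of its countably many relations is solvable on a set of positive measure. By Lemma 4.1, with $T$ struck from the list, it is then solvable on all of $\Lambda$.

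Thus at each point of $\Lambda$ one fixed relation holds for every $T$. The pattern of coincidences and signs among the finitely many entries involved is constant on a set of positive measure. This gives a single solvable system (4.2), in which $x_1,\dots,x_{2\nu}$ stand for the given modes.

This system is solvable at the flat states for an interval of depths. By countability, one fixed assignment of signs and of distinct labels $(j_q,\sigma_q)$ from (4.1) solves it for uncountably many $h$. By analyticity it solves it for all $h$.

At most one label has $j=1$, and each $j\ge2$ occurs at most twice. So we can choose $T$ such that the indices $j_q$, $q\in T$, are distinct and at least $2$. We show that the relation attached to this $T$ is impossible.

For a relation violating (N1), the coefficient of $\omega_{j_q}$ shows that $x_q$ does not occur. The coefficients of $\omega_1$ and $1$ must then vanish too.

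Write a relation violating (N2) as $\sum e_{j,\sigma}(j\omega_1+\sigma\omega_j)=0$. Independence gives

$$
e_{j,+}=e_{j,-}\quad(j\ge2),\qquad\sum_{j\ge1}j\,e_{j,+}=0 .
$$

By the choice of $T$, the coefficient $e_{j,+}$ is non-zero exactly when $j$ is the index of $x$ or, if $e'\neq0$, of $x'$. The last sum is therefore $\pm ej$, or $\pm j\pm j'$ with $j\ne j'$. Neither is zero. ∎

### 4.3 Transversality

From now on $\vec\mu$ is given by Lemma 4.2. For part (i) of Theorem 1.1 we take $\nu=0$. By (N1), analyticity and compactness, there is $k_0\geq1$ such that

$$
\max_{|\beta|\le k_0}|\partial_\lambda^\beta(e\cdot\mathsf f)|\ge c_0|e|\quad\text{on }\Lambda',\qquad\forall e\in\mathbb R^{\nu+2}.\tag{4.3}
$$

For $\iota=(\ell,a,a')$, with $a=(j,\sigma)$ and $a'=(j',\sigma')$, put

$$
e_\iota=\big(\ell,\ j'-j,\ \sigma'|j'|^{1/2}-\sigma|j|^{1/2}\big).
$$

**Lemma 4.3.** *Along any sequence of distinct indices $\iota$ not of the form $(0,a,a)$, the functions*

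$$
(1+|e_\iota|)^{-1}(\vec\mu\cdot\ell-\Omega_a+\Omega_{a'})
$$

*have a subsequence converging in $C^k$ to some $e\cdot\mathsf f$ with $\frac12\le|e|\le1$.*

*Proof.* By (3.3), $\vec\mu\cdot\ell-\Omega_a+\Omega_{a'}-e_\iota\cdot\mathsf f$ is bounded in $C^k$. This settles the case $|e_\iota|\to\infty$.

If $e_\iota$ is bounded, then $|j|,|j'|\to\infty$, and eventually $j,j'$ have the same sign and $\sigma=\sigma'$. The difference above then tends to $0$ in $C^k$, while $|e_\iota|\ge1$. ∎

### 4.4 Separation of the large eigenvalues

Put $\tau_0=4k_0$ and

$$
\Gamma_J=\big\{\lambda\in\Lambda':\ |\operatorname{Re}(\Omega_a-\Omega_{a'})|\ge\langle a\rangle^{-\tau_0}\ \ \forall\langle a\rangle>J,\ a'\ne a\big\}.
$$

For each $a$, only $O(\langle a\rangle)$ indices $a'$ matter. Lemma 4.3, (4.3) and (2.4) give $|\Lambda'\setminus\Gamma_J|\lesssim J^{-2}$ for large $J$.

**Lemma 4.4.** *Given $k$ and $M_1$, let $M$ and then $J$ be large. There is an invertible $\Psi_0(\lambda)\in I+\mathcal R_{M_1+1}$, of class $C^k$ on $\Lambda'$, such that for $\lambda\in\Gamma_J$ the operator $\Psi_0^{-1}\mathcal A_1\Psi_0$ is block diagonal. It has one block for the indices $\langle a\rangle\le J$ and one scalar entry for each other index.*

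*Proof.* Let $\langle a\rangle>J$ and

$$
\chi_a=\prod_{a'\ne a}\chi\big(\langle a\rangle^{\tau_0}\operatorname{Re}(\Omega_a-\Omega_{a'})\big).
$$

On the support of $\chi_a$, let $z$ run over the circle of radius $\frac14\langle a\rangle^{-\tau_0}$ about $i\Omega_a$. Split $(z-i\operatorname{diag}\Omega)^{-1}=\mathsf G'+\mathsf G''$, where $\mathsf G''$ contains the indices $\langle a'\rangle\le c'\langle a\rangle$ and $c'$ is small.

The operator $\mathsf G''$ is $O(\langle a\rangle^{-1})$ and holomorphic inside the circle. The operators $R\mathsf G'$ and $\mathsf G'R$ are $O(\langle a\rangle^{\tau_0+M_1+1-M})$ in $\mathcal R_{M_1+1}$. Hence the Neumann series for $(z-\mathcal A_1)^{-1}$ converges on the circle, and its terms containing only $\mathsf G''$ integrate to zero.

Let $\mathsf P_a$ be the Riesz projector of this circle and $E_a$ the coordinate projector. Each derivative in $\lambda$ costs a fixed power of $\langle a\rangle$. For large $M$, the operator $\chi_a(\mathsf P_a-E_a)$ is therefore $O(\langle a\rangle^{-2})$ in $C^k(\Lambda',\mathcal R_{M_1+1})$.

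With $E_{\rm low}=\sum_{\langle a\rangle\le J}E_a$, put

$$
\Psi_0=I+\sum_{\langle a\rangle>J}\chi_a(\mathsf P_a-E_a)(E_a-E_{\rm low}).
$$

This is close to $I$ for large $J$. On $\Gamma_J$ all the $\chi_a$ equal $1$ and the circles are disjoint. Hence $\mathsf P_a\Psi_0=\Psi_0E_a$ for $\langle a\rangle>J$, which is the claim. ∎

*Proof of Theorem 1.1(i).* Take $M_1>\tau_0$ and $\lambda\in\Gamma_J$. The scalar entries are $i\Omega_a+O(\langle a\rangle^{-M_1})$. For large $\langle a\rangle$, this eigenvalue is simple and no other eigenvalue has the same imaginary part. By the symmetry of the spectrum it is purely imaginary. For the same reason its analytic continuation remains purely imaginary nearby. Finally, the sets $\Gamma_J$ exhaust $\Lambda'$ up to a null set. ∎

## 5. Diagonalization and measure estimates

Put

$$
n_1=(2\nu+2)^2,\qquad k_1=n_1k_0,\qquad k=k_1+1,\qquad\tau=k_1(\nu+4).
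$$

The remaining constants are chosen in the order $M_1,M,s,J,\Lambda_0,\gamma,\delta,\varepsilon$.

### 5.1 The block normal form

Take $J$ so large that the eigenvalues $\pm i\mu_1,\dots,\pm i\mu_\nu$ belong to the low block of Lemma 4.4. Fix $\lambda_0\in\Gamma_J$ in the interior of $\Lambda'$ such that the wave is not flat, the inequalities (N2) hold, and $\vec\mu\cdot\ell\ne m_1^0j$ for all $p\ne0$. Almost every point of $\Gamma_J$ qualifies.

For all $\lambda$, replace $\Psi_0^{-1}\mathcal A_1\Psi_0$ by its block diagonal part. This changes nothing on $\Gamma_J$.

By (N2), all eigenvalues at $\lambda_0$ are simple except for a double zero. On a small closed ball $\Lambda_0$ about $\lambda_0$, a $C^k$ change of basis therefore splits the low block into scalar entries and one $2\times2$ block. Multiply the basis vectors belonging to $\pm i\mu_i$ by $e^{\pm i\varphi_i}$, and call the resulting transformation $\mathcal O$.

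Merge these $2\nu$ directions and the $2\times2$ block into one *resonant block*, labelled $*$. At $\delta=0$ and $\lambda\in\Gamma_J\cap\Lambda_0$ this block is nilpotent. The other low directions keep arbitrary labels with $\langle a\rangle\le J$. We obtain an operator

$$
\omega\cdot\partial_\varphi-\mathcal N-R,\qquad\mathcal N=\operatorname{diag}\mathcal N_a,\tag{5.1}
$$

defined for all $(\lambda,\mathsf u)$, with the following properties:

- $R=O(\delta)$ in $\mathcal R_{M_1}$, together with $k$ parameter derivatives;
- for $\langle a\rangle>J$, the difference $\mathcal N_a-i\Omega_a$ depends only on $\lambda$ and is $O(\langle a\rangle^{-1})$ in $C^k$;
- the other blocks depend only on $\lambda$;
- (5.1) is conjugate to $\mathcal L$ by $\mathcal T_1\Psi_0\mathcal O$ if $\lambda\in\Gamma_J$ and (2.2) holds.

Here we have placed in $R$ all $O(\delta)$ terms other than the variation of the high $\Omega_a$. In particular $R$ contains the commutator of $\Psi_0$ with $\operatorname{diag}(\Omega_a-\Omega_a^0)$.

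### 5.2 KAM reducibility

Add a dummy scalar block $\mathcal N_o=0$, and give the labels $*$ and $o$ weight $1$. For $\iota=(\ell,a,a')$ with $a\ne o$, put $\langle\iota\rangle=|\ell|+\langle a\rangle+\langle a'\rangle$ and

$$
T_\iota Y=i\,\omega\cdot\ell\,Y-\mathcal N_aY+Y\mathcal N_{a'},\qquad\Delta_\iota=\det T_\iota .
$$

Each $T_\iota$ acts on a space of dimension at most $n_1$. Let $\mathcal I$ consist of these indices, except $(0,a,a)$ and $(0,*,o)$. We also include in $\mathcal I$ the indices $p\ne0$, with $\Delta_p=i(\omega\cdot\ell-m_1j)$.

**Proposition 5.1 (Reducibility).** *Let $M_1$ be large and $\delta$ small. There is a block diagonal $\mathcal N^\infty(\lambda,\mathsf u)$, with $\mathcal N^\infty_a-\mathcal N_a=O(\delta)$ in $C^k$ uniformly in $a$, with the following property. Suppose that $\lambda\in\Gamma_J\cap\Lambda_0$ and that the divisors computed with $\mathcal N^\infty$ satisfy*

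$$
|\Delta_\iota(\lambda,\mathsf u)|\ge2\gamma\langle\iota\rangle^{-\tau}\qquad\forall\iota\in\mathcal I.\tag{5.2}
$$

*Then there is $\Psi$ with $|\Psi-I|_{M_1/2}=O(\delta)$ such that*

$$
\mathcal T^{-1}\mathcal L\mathcal T=\omega\cdot\partial_\varphi-\mathcal N^\infty,\qquad\mathcal T=\mathcal T_1\Psi_0\mathcal O\Psi .
$$

*Proof.* At step $n$, let $[R]$ be the block diagonal part of the $\varphi$-average of $R$. Let $R^\le$ be the part of $R$ with $\langle\iota\rangle\le K_n$. For these indices, other than $(0,a,a)$, define

$$
Y_{aa'}(\ell)=\chi\big(\gamma^{-1}\langle\iota\rangle^\tau|\Delta_\iota|\big)\,T_\iota^{-1}R_{aa'}(\ell),
$$

using the current normal form. The other entries of $Y$ are zero. Put

$$
\mathcal N_+=\mathcal N+[R^\le],\qquad R_+=(I+Y)^{-1}\big(R-R^\le+RY-Y[R^\le]\big).
$$

When the cut-offs equal $1$, the map $I+Y$ conjugates (5.1) to $\omega\cdot\partial_\varphi-\mathcal N_+-R_+$.

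Include $k$ parameter derivatives in all norms. Cramer's rule gives $|Y|_r\lesssim K_n^\alpha|R|_r$, with $\alpha\ge n_1+\tau$ depending only on $k,\tau,\nu$. Hence $x_n=|R|_0$ and $y_n=|R|_{M_1}$ satisfy the inequalities of Lemma 2.3. The normal forms converge, and by interpolation the product of the maps $I+Y$ converges in $I+\mathcal R_{M_1/2}$.

For $\langle\iota\rangle\le K_n$, the divisors at step $n$ differ from their limits by $O(\delta K_n^{n_1-\alpha})$. For small $\delta$, condition (5.2) therefore makes all the cut-offs equal to $1$. It also contains (2.2). ∎

From now on $\Delta_\iota$ denotes the final divisors. They satisfy

$$
|\partial_{\mathsf u}\Delta_\iota|\lesssim\langle\iota\rangle^{n_1}.\tag{5.3}
$$

### 5.3 Measure estimates

**Lemma 5.2.** *One can shrink $\Lambda_0$, independently of $\gamma$, so that for small $\delta$ the following holds. If $\mathsf u(\lambda)$ has $C^k$ norm at most $1$, then for all $\iota\in\mathcal I$*

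$$
\big|\{\lambda\in\Lambda_0:\ |\Delta_\iota(\lambda,\mathsf u(\lambda))|\le3\gamma\langle\iota\rangle^{-\tau}\}\big|\le C\gamma^{1/k_1}\langle\iota\rangle^{-\nu-4},
$$

*with $C$ independent of $\gamma$.*

*Proof.* Define $e_\iota$ as in Section 4.3, with $j=0$ for the labels $*$ and $o$, and put $e_p=(\ell,-j,0)$. Normalize $\Delta_\iota$ by dividing it by $(1+|e_\iota|)^n$, where $n\le n_1$ is the size of the determinant.

First let $\delta=0$. The proof of Lemma 4.3 shows that the normalized divisors are bounded in $C^k$ and accumulate only at functions $(i\,e\cdot\mathsf f)^n$ with $\frac12\le|e|\le1$. Indeed the finitely many low blocks are bounded, and they occur infinitely often only if $|e_\iota|\to\infty$.

By (4.3), these limit functions vanish to order at most $k_1$ at each point. By compactness, all but finitely many normalized divisors satisfy the hypotheses of (2.4) with $m=k_1$ and uniform constants.

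The remaining divisors do not vanish at $\lambda_0$. In fact the eigenvalues of $T_\iota$ there are $i(\vec\mu\cdot\ell-x+x')$, where $x$ and $x'$ are zero or are signed frequencies other than the chosen modes. These numbers are non-zero by the choice of $\lambda_0$. Shrink $\Lambda_0$ so that these finitely many divisors vanish nowhere on it.

For $\delta>0$, formula (3.3) and Proposition 5.1 show that each normalized divisor changes by $O(\delta)$ in $C^k$, uniformly in $\iota$. So (2.4) still applies when $\delta$ is small. ∎

## 6. Approximate inverse

We look for a solution with $U=S+\varepsilon u$ and $c=c(\lambda)+\varepsilon\kappa$. Put $W=(u,\omega,\kappa)$ and

$$
\begin{aligned}
\mathcal F(\lambda,W)&=\varepsilon^{-1}\big((\omega\cdot\partial_\varphi-c\partial_x)U-X(U,h)\big)\\
&=(\omega\cdot\partial_\varphi-c\partial_x)u-\kappa\,\partial_xS-\int_0^1d_UX(S+t\varepsilon u,h)\,u\,dt .
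\end{aligned}\tag{6.1}
$$

Let $r_0=d+4$. For $u$ in a bounded subset of $H^{r_0}$, the map $\mathcal F$ is smooth with values in $L^2$, uniformly for small $\varepsilon$. Call a function *even* or *odd* if $\rho f=f$ or $\rho f=-f$. If $u$ is even then $\mathcal F$ is odd, and $\mathcal L$ anticommutes with $\rho$.

The starting point is

$$
W_0=(u_0,\vec\mu,0),\qquad u_0=\sum_i\operatorname{Re}(e^{i\varphi_i}v_i).
$$

The function $u_0$ is even, and $\mathcal F(\lambda,W_0)=O(\varepsilon)$ in $C^k(\Lambda_0,L^2)$. The differential of $\mathcal F$ in $W$ is

$$
\mathcal F'\,\hat W=\mathcal L\hat u+\hat\omega\cdot\partial_\varphi u-\hat\kappa\,\partial_xU .
$$

The point $W$ corresponds to $\mathsf u=\delta^{-1}(\omega-\vec\mu,\varepsilon\kappa,\varepsilon u)$ in (2.1).

**Proposition 6.1 (Approximate inverse).** *There is $\alpha$, depending only on $\nu$ and $\tau$, such that the following holds for large $M_1,s$ and small $\delta$. Let $u$ be real and even, let $\varepsilon+\|W-W_0\|_s$ be small, and let $\lambda\in\Gamma_J\cap\Lambda_0$ satisfy (5.2).*

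*Then for each $N\ge1$ there is a linear map $Q_N$, defined on real odd functions $f=P_Nf$, such that*

$$
\|Q_Nf\|_{r_0}\lesssim N^\alpha\|f\|_0,\qquad\|\mathcal F'Q_Nf-f\|_0\lesssim N^{-1}\|f\|_0 .
$$

*The $u$-component of $Q_Nf$ is a real even trigonometric polynomial of degree $O(N)$. The constants are uniform in $\lambda,W,\varepsilon$.*

*Proof.* By (5.2) with $a'=o$, the operator $\omega\cdot\partial_\varphi-\mathcal N^\infty$ is invertible on every block $(\ell,a)\ne(0,*)$, with inverse $O(\langle\ell,a\rangle^{\tau+n_1})$. Extend this inverse by zero on the block $(0,*)$, and let $Q$ be its conjugate by $\mathcal T$. Let $\pi f\in\mathbb C^{2\nu+2}$ be the $(0,*)$ component of $\mathcal T^{-1}f$. Then

$$
\mathcal LQf=f\qquad\text{whenever }\pi f=0 .
$$

The operators $\Psi_0^{\pm1},\mathcal O^{\pm1},\Psi^{\pm1}$ have type $(0,M_1/2)$. By Proposition 3.2 and Lemma 2.2, $Q$ and $\mathcal T^{-1}$ have type $(\alpha',n)$. Here $\alpha'$ depends only on $\nu,\tau$, and $n$ is as large as we wish.

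At $\delta=0$, the map $\pi$ is an isomorphism on the space spanned by $E_0$ and the functions $e^{i\varphi_i}v_i$, $e^{-i\varphi_i}\bar v_i$. This space is

$$
\mathcal E^+\oplus\operatorname{span}(\partial_{\varphi_i}u_0,\partial_xS),
$$

where $\mathcal E^+$ is its even part. As $\delta\to0$, the map $\pi$ converges on $H^{s-1}$ to its value at $\delta=0$. Hence $\pi$ is uniformly invertible on

$$
\mathcal E^+\oplus\operatorname{span}(\partial_{\varphi_i}u,\partial_xU).
$$

Given $f$, choose $g$ in this space with $\pi g=\pi f$. Then $\|g\|_{s-1}\lesssim N^{\alpha'+d}\|f\|_0$ and

$$
\mathcal LQ(f-g)+g=f .
$$

Take the odd part of this identity, and then its real part. The $\mathcal E^+$ component of $g$ disappears. We get $\mathcal F'\hat W=f$, where $\hat u$ is the real even part of $Q(f-g)$.

Define $Q_Nf$ by replacing $\hat u$ with $P_{CN}\hat u$. Lemma 2.2 gives the first estimate and shows that

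$$
\|(I-P_{CN})Qf\|_{r_0}\lesssim N^{-1}\|f\|_0 .
$$

It also bounds $Qg$ in $H^{r_0+\alpha'+d+1}$ when $s$ is large. So the same estimate holds for $(I-P_{CN})Qg$, which gives the second estimate. ∎

## 7. Proof of Theorems 1.1 and 1.2

### 7.1 The Nash–Moser iteration

Put

$$
q=2\big(\alpha+s+k(\alpha+1)\big),\qquad N_0=\varepsilon^{-1/(q+1)},\qquad N_{n+1}=N_n^{1+1/(2q)},\qquad\varsigma_n=N_n^{-\alpha-1}.
$$

We construct $C^k$ maps $W_n$ on the whole ball $\Lambda_0$, with corresponding $\mathsf u_n$. We put $\mathcal G_{-1}=\Gamma_J\cap\Lambda_0$ and

$$
\mathcal G_n=\big\{\lambda\in\mathcal G_{n-1}:\ |\Delta_\iota(\lambda,\mathsf u_n(\lambda))|\ge(2+2^{-n})\gamma\langle\iota\rangle^{-\tau}\ \ \forall\iota\in\mathcal I\big\}.
$$

Write $\mathcal F_n=\mathcal F(\lambda,W_n(\lambda))$. We claim that, for small $\varepsilon$:

**(a)** $\varsigma_n^{|\beta|}\|\partial_\lambda^\beta\mathcal F_n\|_0\le N_n^{-q}$ for $|\beta|\le k$, at all points within distance $2\varsigma_n$ of $\mathcal G_{n-1}$;

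**(b)** $u_{n+1}-u_n$ is real, even and of degree $O(N_n)$, and $\|W_{n+1}-W_n\|_{C^k(\Lambda_0,H^s)}\lesssim N_n^{-q/2}$.

Statement (a) holds for $n=0$ because $\varepsilon=N_0^{-q-1}$. Assume (a) at step $n$ and (b) at the earlier steps. Then $W_n-W_0$ and $\mathsf u_n$ are small in $C^k$.

Choose points $\lambda_i\in\mathcal G_n$ and cut-offs $\chi_i$ supported in the balls of radius $2\varsigma_n$ about them. We require bounded overlap, $\partial^\beta\chi_i=O(\varsigma_n^{-|\beta|})$, and $\sum\chi_i=1$ within distance $\varsigma_n$ of $\mathcal G_n$.

Let $\mathcal F'_i$ and $Q_i$ be the operators of Proposition 6.1 at $(\lambda_i,W_n(\lambda_i))$, with $N=N_n$. They do not depend on $\lambda$. Define

$$
W_{n+1}=W_n-\sum_i\chi_i\,Q_iP_{N_n}\mathcal F_n .
$$

The correction is $O(N_n^{s+\alpha-q}\varsigma_n^{-k})$ in $C^k(\Lambda_0,H^s)$. This proves (b).

Within distance $\varsigma_n$ of $\mathcal G_n$, Taylor's formula gives

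$$
\begin{aligned}
\mathcal F_{n+1}={}&(I-P_{N_n})\mathcal F_n-\sum_i\chi_i(\mathcal F'_iQ_i-I)P_{N_n}\mathcal F_n\\
&-\sum_i\chi_i\big(\mathcal F'(\lambda,W_n(\lambda))-\mathcal F'_i\big)Q_iP_{N_n}\mathcal F_n+O\big((W_{n+1}-W_n)^2\big).
\end{aligned}
$$

In the weighted norm of (a), the last three terms are bounded by constants times

$$
N_n^{-q-1},\qquad\varsigma_nN_n^{\alpha-q},\qquad N_n^{2\alpha-2q}.
$$

Each of these is at most $N_n^{-q-1}$.

For the first term, note that (6.1) commutes with translations in $\theta$, acting jointly on $S$ and $u$. By (b), every $\theta$-derivative of $u_n$ costs at most a factor $O(N_{n-1})$, where $N_{-1}=1$. The chain rule therefore gives

$$
\|\partial_\lambda^\beta\mathcal F_n\|_r\lesssim_rN_{n-1}^r\qquad\text{for every integer }r .
$$

With $r=(q+1)(2q+1)$, taking $\alpha$ and $s$ to be integers, the first term is $O(N_n^{-q-1})$ as well.

Since $N_{n+1}^{-q}=N_n^{-q-1/2}$ and $2\varsigma_{n+1}\le\varsigma_n$, statement (a) follows at step $n+1$.

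The maps $W_n$ converge to some $W_\infty$, and $\|W_\infty-W_0\|_s\to0$ as $\varepsilon\to0$. On the compact set $\mathcal G_\infty=\bigcap\mathcal G_n$ we have $\mathcal F(\lambda,W_\infty)=0$, and (5.2) holds in the limit. In particular the frequency vector is Diophantine.

### 7.2 Proof of Theorem 1.1(ii)

Let $n\ge1$ and $\lambda\in\mathcal G_{n-1}\setminus\mathcal G_n$. By (5.3) and (b), an index $\iota$ responsible for the exclusion satisfies

$$
2^{-n}\gamma\langle\iota\rangle^{-\tau}\lesssim\langle\iota\rangle^{n_1}N_{n-1}^{-q/2}.
$$

For small $\varepsilon$ this forces $\langle\iota\rangle\ge2^n$. Lemma 5.2 then gives

$$
|(\Gamma_J\cap\Lambda_0)\setminus\mathcal G_\infty|\le C\gamma^{1/k_1}\sum_{n\ge0}\ \sum_{\langle\iota\rangle\ge2^n}\langle\iota\rangle^{-\nu-4}\le C'\gamma^{1/k_1},
$$

with $C'$ independent of $\gamma$.

Given any tolerance, choose $\Lambda'$ and then $J$ so that $\Lambda\setminus\Gamma_J$ has small measure. Cover $\Gamma_J$, up to small measure, by finitely many balls $\Lambda_0$. Then choose $\gamma$, $\delta$ and $\varepsilon$. Letting the tolerance tend to zero slowly with $\varepsilon$ proves the theorem. ∎

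### 7.3 Proof of Theorem 1.2

Proposition 5.1 applies at the exact solution. It reduces the linearized equation to $\dot y=\mathcal N^\infty y$. The map $\mathcal Z^{-1}\mathcal T(\varphi)$ is an isomorphism from $H^{1/2}\times H^{1/2}$ to $L^2\times H^{1/2}$, uniformly in $\varphi$.

Since $U$ is real and even, $b$ and $\mathfrak g$ are even functions of $\theta$. The formulas of Section 3 then make $\beta$ odd and $A$ even. All later transformations are given by formulas equivariant under $\rho$ and under complex conjugation, provided the basis and the labels of the low block are chosen equivariantly. We choose them so.

The composition of $\rho$ with complex conjugation acts on the variables $\tilde z-i\sigma w$ by conjugating Fourier coefficients. It anticommutes with $\mathcal L$. Consequently $\mathcal N_a^\infty$ is purely imaginary for $\langle a\rangle>J$.

The same holds for each low scalar entry that is purely imaginary at $\lambda_0$. By simplicity and symmetry, such an entry is purely imaginary on all of $\Lambda_0$. Any other low entry has real part bounded away from zero on $\Lambda_0$, and it keeps this property for small $\delta$. If there is such an entry, there is one with positive real part, and it gives an exponentially growing solution.

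It remains to consider the resonant block. The $\nu+1$ independent odd functions $\partial_{\varphi_i}U$ and $\partial_xU$ lie in the kernel of $\mathcal L$. By (5.2), their images under $\mathcal T^{-1}$ lie in the block $(0,*)$, and so they span its odd part. Thus $\mathcal N_*^\infty$ annihilates odd vectors. It maps even vectors to odd ones, hence $(\mathcal N_*^\infty)^2=0$. This block contributes at most linear growth. ∎

## A. Dirichlet–Neumann operator

Flattening the fluid domain gives an elliptic problem whose coefficients are analytic in $(\eta,h)$. Hence $G$ is analytic in $(\eta,h)$ on Hölder and Sobolev spaces whenever $\eta>-h$; see [21]. We need the following classical fact without any smallness assumption.

**Lemma A.1.** *At the points (2.1), the operator $G-|D|$ is smoothing. If $x+\beta$ is a regular diffeomorphism, then conjugating the Hilbert transform by it changes that operator by a smoothing one.*

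*Proof.* Let $Z(x)=x+i\eta(x)$ or $Z(x)=x+\beta(x)$. The kernel

$$
Z'(x')\cot\frac{Z(x')-Z(x)}2-\cot\frac{x'-x}2
$$

is a regular function of $(\varphi,x,x')$. The second choice of $Z$ proves the second statement.

With the first choice and real $\psi$, consider the function

$$
F(z)=\frac i{2\pi}\int_{\mathbb T}\psi(x')\cot\frac{Z(x')-z}2\,dZ(x'),
$$

which is holomorphic below the surface. By Plemelj's formula, its boundary values differ from those of the flat case by an integral operator with regular kernel.

By the Cauchy–Riemann equations, $\operatorname{Re}F$ therefore has Dirichlet trace $\psi+K_1\psi$, normalized normal derivative $|D|\psi+K_2\psi$, and flux $K_3\psi$ through the bottom. All the $K_i$ have regular kernels.

To obtain the true potential, subtract the harmonic function with data $(K_1\psi,K_3\psi)$. It is a superposition in $x'$ of the solutions with data $(K_1(\cdot,x'),K_3(\cdot,x'))$. By Schauder theory its normal derivative is again given by a regular kernel. ∎

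## B. The global branches of Stokes waves

Let $H>0$ be the conformal mean depth and $\mathcal C_H=-i\coth(HD)$. For $z=(c,Q,w)$, with $w(\xi)$ even and of zero average, put

$$
\mathcal P(z,H)=(Q-2w)\big(w'^2+(1+\mathcal C_Hw')^2\big)-c^2 .
$$

A zero of $\mathcal P$ with $c>0$, $w>-H$ and $1+\mathcal C_Hw'>0$ gives a Stokes wave. Its surface is $\xi\mapsto(\xi+\mathcal C_Hw,w)$, its bottom is $y=-H$, and $\psi=c\,\mathcal C_Hw$. A vertical translation normalizes the average of $\eta$.

We use the following result of Constantin–Strauss–Vărvărucă, at zero vorticity ([12, Theorem 5] and [13, Theorems 2 and 3]). For every $H$ there is a continuous curve of smooth zeros of $\mathcal P$ satisfying these three inequalities. It starts at $w=0$, $c^2=\tanh H$, in the direction $\cos\xi$. It has a real analytic reparametrization around each point. Along it, either the $C^{2,\alpha}$ norm of $z$ diverges or the flow approaches stagnation at the crest. This curve is the *global branch*.

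**Proposition B.1.** *Every wave on a global branch lies in a principal chart.*

*Proof.* Let $l(w)$ be the first cosine coefficient of $w$. The map $z\mapsto(\mathcal P,l)$ is analytic from $\mathbb R^2\times H^2$ to $H^1\times\mathbb R$, on even functions. The principal part of its differential $T$ is

$$
2(Q-2w)\big(w'\partial_\xi+(1+\mathcal C_Hw')|D|\big).
$$

This is elliptic and can be deformed to $|D|$ through elliptic operators. So $T$ is Fredholm of index zero.

Near the start of the branch, put $w=t\tilde w$, $Q=c^2+t\tilde Q$ and $l(\tilde w)=1$, and divide $\mathcal P$ by $t$. The implicit function theorem gives the small amplitude chart $(t,H)$. It also shows that $T$ is invertible for small $t\ne0$. By the analytic Fredholm theorem, applied on successive analytic pieces, $T$ is invertible along the whole branch except at isolated points.

Let $z(t)$ be an analytic parametrization near any point $z(0)$ of the branch. For some $m\ge0$, the operator $t^mT(t)^{-1}$ is analytic. Following Tougeron's device [24], we solve

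$$
\mathcal P\big(z(t)+t^my,\ H+t^{2m}t'\big)=0,\qquad l(y)=0 .
$$

For $t\ne0$ this is equivalent to

$$
y+t^mT(t)^{-1}\big(\mathcal Q(t,y,t'),0\big)=0,
$$

where $\mathcal Q=O(\|y\|^2+|t'|)$ is analytic. The implicit function theorem gives an analytic family of zeros, defined for $(t,t')$ near $0$, which contains this piece of the branch.

At all but isolated points $(t,0)$, the functions $(l,H)$ are local coordinates both on this family and on the zero set of $\mathcal P$. Hence the families attached to overlapping pieces are linked. Finitely many of them join any given point to the start of the branch.

It remains to check analyticity in $(\lambda,x)$. By Gårding's inequality, the linearization of $\mathcal P$ is invertible on the high Fourier modes, with no parity restriction. So, locally, the high modes of a zero are analytic functions of its finitely many low modes and of $(c,Q,H)$. This applies to all small translates of the zeros in our family, and translation acts analytically on the low modes. Thus $w$ is jointly analytic in $(\lambda,\xi)$. Inverting $x=\xi+\mathcal C_Hw$ completes the proof. ∎
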